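\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\He}{\mathbb{H}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\DX}{D_{\mathcal X}}
\newcommand{\e}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Sing}{Sing}

\title{\Large\bf Pogorelov estimates and the singular set for equations of Monge-Amp\`ere type in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

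\begin{abstract}
We study the interior regularity of horizontally convex viscosity solutions to equations of Monge-Amp\`ere type in the Heisenberg groups $\He^n$. The main result identifies the singular set: a solution is $C^\infty$ exactly where it lies strictly below the horizontally convex envelope of its boundary values. The proof rests on an interior second derivative estimate of Pogorelov type, and it covers the equation of prescribed positive horizontal Gauss curvature. We deduce that the singularities form a null set which propagates to the boundary. Solutions of class $C^{1,\alpha}$ with $\alpha>1-1/n$ are smooth, and this exponent is sharp for $n\ge2$. The equation $\det\DX^2u=f$ with zero boundary data has a classical solution in every bounded convex domain.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $n\ge1$, $m=2n$, and let $J$ be the standard symplectic matrix of order $m$, so that $J^T=-J=J^{-1}$. The Heisenberg group $\He^n$ is $\R^m\times\R$, with points $p=(x,t)$, generated by the family $\mX$ of vector fields
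\[
X_i=\partial_{x_i}+(Jx)_i\,T,\qquad T=\partial_t,\qquad i=1,\dots,m .
\]
We write $\DX u=(X_1u,\dots,X_mu)$ and $(\DX^2u)_{ij}=(X_iX_ju+X_jX_iu)/2$, while $Du$ and $D^2u$ are the Euclidean derivatives in all the $m+1$ variables. A continuous function is \emph{$\mX$-convex} if it is convex on each horizontal segment. Our subject is the regularity of the $\mX$-convex viscosity solutions of
\begin{equation}\label{MA}
-\det\DX^2u+H(p,u,\DX u)=0\quad\text{in }\Omega ,
\end{equation}
where $\Omega\subseteq\He^n$ is open. Throughout the paper we assume that $H=H(p,r,q)$ satisfies
\begin{equation}\label{H}
H\in C^\infty(\Omega\times\R\times\R^m),\qquad H>0,\qquad H_r\ge0,\qquad q\mapsto H^{1/m}(p,r,q)\ \text{ is convex}.
\end{equation}
The model cases are $H=f(p)$ and $H=k(p)(1+|q|^2)^{(m+2)/2}$. The second one prescribes the horizontal Gauss curvature of the graph of $u$, in the sense of Danielli, Garofalo, and Nhieu \cite{DGN}.

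In $\R^m$ the interior theory is built on Pogorelov's estimate \cite{Po}, which bounds the Hessian of a solution in the region where it lies below an affine function. This estimate leads to the solvability theorem of Cheng and Yau in convex domains \cite{CY} and to the regularity criterion of Urbas \cite{Ur}. It also enters Caffarelli's theory \cite{Ca}, according to which a solution is singular exactly where it fails to be strictly convex. Pogorelov's examples show that singularities do occur if $m\ge3$.

For the subelliptic equation, Bardi and Mannucci \cite{BM} proved a comparison principle and obtained continuous solutions of the Dirichlet problem. They singled out regularity as an open subject: their solutions are known to have the regularity common to all $\mX$-convex functions \cite{LMS,DGN,JLMS,GM2,Mag}. Monge-Amp\`ere measures and maximum principles in $\He^n$ were studied in \cite{GM1,TZ,BCK}. Goffi \cite{Go} derived estimates for semiconvex supersolutions of fully nonlinear subelliptic equations, and Neelakantan Memana \cite{Me} proved higher regularity for solutions with sufficient initial smoothness. We have found no estimate of Pogorelov type for \eqref{MA} in the literature, nor a description of the singular set.

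There are three obstacles.

\smallskip
1. Pogorelov's argument can be read as differentiating the equation twice along a direction multiplied by the cut-off $\psi=\ell-u$, with $\ell$ affine. In $\He^n$ a vector field $\xi=\zeta\cdot X+\eta T$ produces uncontrolled third derivatives unless $\DX\eta=2J\zeta$, and multiplication by a cut-off destroys this constraint. We use instead the contact vector field with Hamiltonian $\psi^2$, which satisfies the constraint and vanishes with $\psi$. It depends on $\DX u$ and is not a symmetry of the equation. However, the third order terms it creates are favourable or can be absorbed. We embed it in an $(m+2)$-dimensional family of directions, which we vary from point to point in the spirit of Krylov's quasiderivatives \cite{Kr,Zh}.

\smallskip
2. An $\mX$-convex function need not be convex in $t$. So it has no supporting affine function in general, and the sets $\{u<\ell\}$ need not be compact, even for $u=|x|^2$. One has to replace $\ell$ by an arbitrary $\mX$-convex barrier, as Chou and Wang did for Hessian equations in $\R^m$ \cite{CW}. We reduce this case to the affine one in a thin vertical cylinder, whose two ends have an exponentially small influence on its centre.

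\smallskip
3. An a priori estimate is useful only if there are enough smooth solutions. We show that each viscosity solution is locally a uniform limit of smooth solutions of nearby equations. The approximations solve an obstacle problem and are semiconcave, and we prove by a blow-up argument that semiconcave solutions are smooth.

\smallskip
Let $\Sing u$ be the set of the points of $\Omega$ having no neighbourhood in which $u$ is $C^\infty$. If $\Omega$ is bounded and $u\in C(\ol\Omega)$, the $\mX$-convex envelope of the boundary values of $u$ is
\[
\Gamma_u(p):=\sup\{w(p): w\in C(\ol\Omega)\text{ is $\mX$-convex in }\Omega,\ w\le u\text{ on }\partial\Omega\}.
\]
Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{H}. Let $\Omega\subset\He^n$ be any bounded open set and let $u\in C(\ol\Omega)$ be an $\mX$-convex viscosity solution of \eqref{MA}. Then
\[
\Sing u=\{p\in\Omega: u(p)=\Gamma_u(p)\}.
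\]
\end{theorem}

No regularity of the boundary or of the boundary values is required, so the theorem applies locally to every solution. Its core is the counterpart of Pogorelov's estimate.

\begin{theorem}\label{pog}
Assume \eqref{H}. Let $u$ be a smooth $\mX$-convex solution of \eqref{MA}, let $D\Subset\Omega$ be open, and let $\ell$ be an affine function of $(x,t)$ with $\ell\le u$ on $\partial D$. Then
\[
(\ell-u)^4\,D^2u\le C\,I\quad\text{in } D\cap\{u<\ell\}.
\]
The constant $C$ depends only on $n$, a ball containing $D$, the $C^1(\ol D)$ norms of $u$ and $\ell$, and the $C^2$ norm of $\log H$ on the corresponding range of its arguments.
\end{theorem}

Theorem \ref{main} has the following consequences for the singular set.

\begin{theorem}\label{sing}
Assume \eqref{H} and let $u$ be an $\mX$-convex viscosity solution of \eqref{MA}.
\begin{itemize}
\item[(i)] The set $\Sing u$ has Lebesgue measure zero, and none of its connected components is compact.
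\item[(ii)] If $u\in C^{1,\alpha}_{loc}(\Omega)$ with $\alpha>1-1/n$, then $u\in C^\infty(\Omega)$. For $n\ge2$ this fails if $\alpha=1-1/n$.
\end{itemize}
\end{theorem}

It also gives the analogue of the theorem of Cheng and Yau.

\begin{theorem}\label{dir}
Let $\Omega\subset\He^n$ be bounded and open.
\begin{itemize}
\item[(i)] Under \eqref{H}, an $\mX$-convex viscosity solution $u\in C(\ol\Omega)$ of \eqref{MA} with affine boundary values belongs to $C^\infty(\Omega)$.
\item[(ii)] If $\Omega$ is convex and $f\in C^\infty(\Omega)$ is positive and bounded, there is a unique $\mX$-convex $u\in C^\infty(\Omega)\cap C(\ol\Omega)$ such that $\det\DX^2u=f$ in $\Omega$ and $u=0$ on $\partial\Omega$.
\end{itemize}
\end{theorem}

Section \ref{approx} contains the definitions and the approximation by smooth solutions. Section \ref{apriori} proves the a priori estimates and can be read independently, apart from the notation. Section \ref{reg} gives the proofs of Theorems \ref{main}, \ref{sing}, and \ref{dir}, with some examples.

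\section{Approximation by smooth solutions}\label{approx}

\subsection{Definitions and known results}

The group law and the dilations are
\[
(x,t)\circ(x',t')=(x+x',\,t+t'+Jx\cdot x'),\qquad \delta_\rho(x,t)=(\rho x,\rho^2t).
\]
The $X_i$ are left invariant. The right invariant fields are the linear combinations of $T$ and $Y_i=\partial_{x_i}-(Jx)_iT$, and they commute with every $X_j$. Left translations are affine maps, and the integral curves of left or right invariant fields are straight lines. For right invariant $Y,Y'$ we have
\begin{equation}\label{hess}
\begin{gathered}
(\DX^2u)_{ij}=D^2u(X_i,X_j),\qquad X_iX_ju=(\DX^2u)_{ij}-J_{ij}Tu,\\
D^2u(Y,Y')=\tfrac12(YY'+Y'Y)u .
\end{gathered}
\end{equation}
In particular $\DX^2\ell=0$ for each affine function $\ell$ of $(x,t)$. The words affine, convex, semiconcave, and Lipschitz have their Euclidean meaning unless otherwise stated.

A continuous function $u$ is $\mX$-convex if and only if $\DX^2u\ge0$ in the viscosity sense. In that case $|\DX u|$ is locally bounded in terms of $\sup|u|$, so $u$ is locally Lipschitz for the Carnot-Carath\'eodory distance \cite{LMS,JLMS}. We use the notion of solution of \cite{BM}.

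\begin{definition}
An $\mX$-convex function $u$ is a \emph{subsolution} of \eqref{MA} if $\det\DX^2\phi\ge H(p,u,\DX\phi)$ at each point where a $C^2$ function $\phi$ touches $u$ from above. It is a \emph{solution} if, in addition, the opposite inequality holds at each point where $\phi$ touches $u$ from below and $\DX^2\phi>0$.
\end{definition}

Besides standard facts on viscosity solutions \cite{CIL,CC}, we need three results. Here $S^{2,\nu}$ is the space of the functions $v$ with $v,X_iv,X_iX_jv\in L^\nu$.

\begin{itemize}
\item[(a)] \emph{Comparison} \cite[Theorem 1.1]{BM}. If $v$ is a subsolution and $u$ is a solution in $D\Subset\Omega$, both continuous in $\ol D$, then $\sup_D(v-u)\le\max_{\partial D}(v-u)^+$.
\item[(b)] \emph{Strong minimum principle} \cite{BG}. Let $K\ge1$ and let $v\ge0$ be a continuous viscosity supersolution of $\min_{K^{-1}I\le a\le KI}\tr(a\DX^2v)\le0$ in $\He^n$. If $v$ vanishes at one point, then $v\equiv0$.
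\item[(c)] \emph{$L^\nu$ estimates} \cite{BB}. Let $(a^{ij})$ be symmetric, bounded, uniformly positive definite, and of vanishing mean oscillation (VMO) on Carnot-Carath\'eodory balls. For $1<\nu<\infty$, $D'\Subset D$, and $v\in S^{2,\nu}(D)$,
\[
\|v\|_{S^{2,\nu}(D')}\le C\big(\|a^{ij}X_iX_jv\|_{L^\nu(D)}+\|v\|_{L^\nu(D)}\big).
\]
The constant depends on the coefficients only through their ellipticity and VMO modulus. By the usual interpolation, the operator may also contain first order horizontal terms with bounded coefficients.
\end{itemize}

We mollify on the left,
\begin{equation}\label{moll}
v^{(\e)}(p)=\int v(p'\circ p)\varrho_\e(p')\,dp',
\end{equation}
where $\varrho_\e$ is an even Euclidean mollifier. This operation commutes with the $X_i$ and preserves $\mX$-convexity. Set $h:=H^{1/m}$.

\begin{lemma}\label{smoothing}
Each subsolution $v$ is a locally uniform limit of smooth $\mX$-convex functions $v_j$ such that, locally uniformly,
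\[
(\det\DX^2v_j)^{1/m}\ge h(p,v,\DX v_j)-o(1).
\]
\end{lemma}

\begin{proof}
The sup-convolution $\max_{p'}[v(p'\circ p)-|p'|^2/\e]$ is semiconvex, and locally it is a supremum of small left translates of $v$ minus constants. Since $\DX v$ is locally bounded, the sup-convolution is $\mX$-convex and satisfies the stated inequality in the viscosity sense, hence almost everywhere. The singular part of its Hessian is nonnegative. Now apply \eqref{moll} and Jensen's inequality, using the concavity of $\det^{1/m}$, the convexity of $h$ in $q$, and the continuity of $h$ and $v$.
\end{proof}

\subsection{Semiconcave solutions are smooth}

For $K\ge1$ let $\mathcal A$ be the set of the symmetric matrices $a$ with $\det a=1$ and $K^{-2}I\le a\le K^2I$, and put
\[
F(S):=\min_{a\in\mathcal A}\tr(aS).
\]
Then $F$ is concave, superadditive, and uniformly elliptic, and $F(S)=m(\det S)^{1/m}$ if $K^{-1}I\le S\le KI$.

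For $\lambda\in\R$ let $\mathcal U$ be the set of the functions $U$ on $\He^n$ such that
\begin{itemize}
\item $U-K|x|^2$ is concave, $|TU|\le K$, and $K^{-1}I\le\DX^2U\le KI$;
\item $\tr(a\DX^2U)\ge\lambda$ in the sense of distributions for all $a\in\mathcal A$, and $F(\DX^2U)\le\lambda$ in the viscosity sense;
\item $U(0)=0$ and $\DX U(0)=0$.
\end{itemize}
By \eqref{hess} all the $X_iX_jU$ are bounded, so $\DX U$ is Lipschitz for the Carnot-Carath\'eodory distance. The set $\mathcal U$ is compact for locally uniform convergence and invariant under $U\mapsto R^{-2}U\circ\delta_R$.

\begin{lemma}\label{liouville}
If $U\in\mathcal U$, then $\DX^2U$ is a constant matrix $S_0$, and $F(S_0)=\lambda$.
\end{lemma}

\begin{proof}
By concavity the limits $c_\pm=\lim_{t\to\pm\infty}U(x,t)/t$ exist, are independent of $x$, and satisfy $c_+\le TU\le c_-$. Let $U_\infty\in\mathcal U$ be a limit point of $R^{-2}U\circ\delta_R$ as $R\to\infty$. Then $TU_\infty\ge c_+$, and $U_\infty(0,t)=c_\pm t$ for $\pm t\ge0$. Hence
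\[
v(x,t):=U_\infty(x,t+1)-U_\infty(x,t)-c_+
\]
is nonnegative and vanishes at the origin.

The mollifications of $U_\infty$ are classical subsolutions of $F=\lambda$, and $U_\infty(x,t+1)$ is a viscosity supersolution. By superadditivity and stability, $F(\DX^2v)\le0$ in the viscosity sense. So $v\equiv0$ by (b), and evaluating at $(0,-1)$ gives $c_-=c_+$.

Therefore $U=U_0(x)+c_+t$, where $U_0$ has bounded Hessian and solves $F(D^2U_0)=\lambda$ in $\R^m$. The Evans-Krylov estimate \cite[Theorem 6.6]{CC}, applied on large balls, shows that $D^2U_0$ is constant.
\end{proof}

\begin{proposition}\label{semiconcave}
A locally semiconcave solution $u$ of \eqref{MA} is of class $C^\infty$.
\end{proposition}

\begin{proof}
We work in a small ball, where $u$ is semiconcave and Lipschitz. Along horizontal lines $u$ is also convex, so $S:=\DX^2u\in L^\infty$. By \eqref{hess} all the $X_iX_ju$ are bounded and $\DX u$ is continuous. The equation holds at the points of twice differentiability, hence a.e. Thus, for $K$ large,
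\[
K^{-1}I\le S\le KI,\qquad F(S)=m\,h(p,u,\DX u)\quad\text{a.e.},
\]
and the right-hand side is continuous. By Jensen's lemma \cite[Lemma A.3]{CIL}, $u$ is a viscosity supersolution of this equation.

\emph{Step 1: $S$ is locally VMO.} Take $\rho_j\to0$ and points $p_j$ converging to an interior point, and set
\[
u_j(p)=\rho_j^{-2}\big[u(p_j\circ\delta_{\rho_j}p)-u(p_j)-\rho_j\DX u(p_j)\cdot x\big].
\]
Semiconcavity gives $D^2u_j\le C\,\mathrm{diag}(I_m,\rho_j^2)$. So, if $K$ is large, a subsequence converges to some $U\in\mathcal U$, for a suitable $\lambda$. By Lemma \ref{liouville}, $S_j:=\DX^2u_j$ converges weakly$^*$ to a constant $S_0$, and $\det S_j\to\det S_0$ in $L^\infty_{loc}$. The uniform concavity of $\log\det$ on $[K^{-1}I,KI]$ gives
\[
c\,|S_j-S_0|^2\le\log\det S_0-\log\det S_j+\tr\big(S_0^{-1}(S_j-S_0)\big).
\]
Hence $S_j\to S_0$ in $L^2_{loc}$. Since the sequences were arbitrary, $S$ is locally VMO.

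\emph{Step 2: differentiation of the equation.} Let $Y$ be right invariant. Denote by $v^s$ the left translate of $v$ by $\exp(sY)$, and put $\Delta_sv=(v^s-v)/s$. The function $\Delta_su\in S^{2,\infty}_{loc}$ is bounded uniformly in $s$ and satisfies
\[
|a_s^{ij}X_iX_j\Delta_su|\le C(1+|\DX\Delta_su|),\qquad a_s=\int_0^1(\sigma S^s+(1-\sigma)S)^{-1}d\sigma .
\]
The matrices $a_s$ are uniformly elliptic and uniformly VMO. By (c), $Yu\in S^{2,\nu}_{loc}$ for all finite $\nu$. Thus $u$, $X_iu$, $X_iX_ju$ belong to $W^{1,\nu}_{loc}$.

Suppose these functions belong to $W^{k,\nu}_{loc}$ for all finite $\nu$ and some $k\ge1$. Then $u\in W^{k+1,\nu}_{loc}$, by \eqref{hess}. A derivative $v$ of $u$ of order $k$ along right invariant fields lies in $S^{2,\nu}_{loc}\cap W^{1,\nu}_{loc}$. It solves
\[
\tr(S^{-1}\DX^2v)-(\log H)_q\cdot\DX v=G,
\]
where $G$ and the coefficients lie in $W^{1,\nu}_{loc}$ for all finite $\nu$. Applying (c) to $\Delta_sv$, we pass from $k$ to $k+1$.
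\end{proof}

\subsection{An obstacle problem}

For $\delta\in(0,1]$ put $h_\delta=h+\delta|q|^2$. The function $h_\delta^m$ satisfies \eqref{H}, with local bounds independent of $\delta$. The averaging of translates in the next proof goes back to Bedford and Taylor \cite{BT}.

\begin{proposition}\label{density}
Let $u$ be a solution of \eqref{MA} and let $D\Subset\Omega$ be open. For small $\delta>0$ there are $\mX$-convex functions $u_\delta\in C^\infty(D)$ such that
\begin{equation}\label{MAd}
(\det\DX^2u_\delta)^{1/m}=h_\delta(p,u_\delta,\DX u_\delta)\quad\text{in }D,
\end{equation}
and $u_\delta\to u$ uniformly in $D$ as $\delta\to0$.
\end{proposition}

\begin{proof}
Fix $D\Subset D'\Subset\Omega$. The values and horizontal gradients of all the subsolutions considered below stay in a fixed bounded set. Let $L$ be a Lipschitz constant of $h_\delta$ in $q$ on that set.

As in \cite[Section 3]{BM}, we use the function $\varphi=e^{\lambda|x|^2}-C$. For $\lambda$ and $C$ large, near $\ol{D'}$,
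\[
\varphi\le-1,\qquad(\det\DX^2\varphi)^{1/m}=2\lambda e^{\lambda|x|^2}(1+2\lambda|x|^2)^{1/m}\ge L|\DX\varphi|+1 .
\]
By Minkowski's determinant inequality and $H_r\ge0$, for small $\e$ we have:
\begin{equation}\label{repair}
\text{if $v$ is a subsolution with right-hand side $h_\delta-\e$, then $v+\e\varphi$ is a subsolution of \eqref{MAd}.}
\end{equation}
Lemma \ref{smoothing} and \eqref{repair} provide a smooth subsolution $\ul u$ of \eqref{MAd} near $\ol{D'}$ with $|\ul u-u|\le\omega$, where $0<\omega\to0$ as $\delta\to0$.

Choose $0\le\chi\in C_c^\infty(D')$ with $\chi=3\omega$ in $D$. Let $v$ be the supremum of the subsolutions of \eqref{MAd} in $D'$ lying between $\ul u$ and $\ul u+\chi$. These coincide with $\ul u$ near $\partial D'$, so by convexity along lines their horizontal gradients are uniformly bounded. Hence $v$ is continuous and is a subsolution. We extend it by $\ul u$ outside $D'$.

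Since $v$ is also a subsolution of \eqref{MA}, (a) gives $v\le u+\omega$. Therefore $|v-u|\le\omega$, and $v<\ul u+\chi$ in $D$. The bump construction of Perron's method, in the form given in \cite[Theorem 4.1]{BM}, shows that $v$ solves \eqref{MAd} in $D$.

It remains to prove that $v$ is semiconcave. Let $p'$ be close to the origin, $s=|p'|$, $p_\pm=(\pm p')\circ p$, and $v_\pm(p)=v(p_\pm)$. By \eqref{repair}, $v_++Cs\varphi$ is a subsolution, and it lies below $\ul u+\chi$ if $C$ is large. Its maximum with $\ul u$ is a competitor, so $v_+\le v+Cs$. Thus $v$ is Lipschitz.

Next, $p=(p_++p_-)/2$ and $|v_+-v_-|\le Cs$. Moreover $h_\delta+C_\delta(|p|^2+r^2)$ is locally convex in $(p,r,q)$ on the relevant range. By the concavity of $\det^{1/m}$, the average $(v_++v_-)/2$ is a subsolution with right-hand side $h_\delta-Cs^2$. (This is first checked for the functions of Lemma \ref{smoothing} and then follows by stability.) The same competitor argument, with $Cs^2\varphi$, gives
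\[
v(p_+)+v(p_-)-2v(p)\le Cs^2 .
\]
So $v$ is semiconcave, with a constant depending on $\delta$, and $u_\delta:=v$ is smooth in $D$ by Proposition \ref{semiconcave}.
\end{proof}

\section{A priori estimates}\label{apriori}

\subsection{The linearized operator and the gradient bound}

In this section $u$ is a smooth $\mX$-convex solution, and we work in a relatively compact subset of $\Omega$. Set
\[
S=\DX^2u,\qquad a=S^{-1},\qquad\tau=\tr a,\qquad d=(\log H)_q,
\]
\[
L_0=a^{ij}X_iX_j,\qquad\mL=L_0-d\cdot\DX .
\]
For $v,v'\in\R^m$ we write $\langle v,v'\rangle_a=av\cdot v'$ and $|v|_a^2=\langle v,v\rangle_a$. For a vector valued function $V$, the matrix $\DX V$ has entries $(\DX V)_{ji}=X_iV_j$. Given an affine function $\ell$, we put
\[
\psi=\ell-u,\qquad y=-\DX\psi,\qquad\theta=-T\psi,\qquad b=\DX\theta=\DX Tu .
\]

Constants, including those in $O(\cdot)$, depend on $n$, a ball containing the domain, bounds for $u,\DX u,\ell,D\ell$, and the $C^2$ norm of $\log H$ on the corresponding range. After Lemma \ref{grad} they may also depend on a bound for $Tu$. Since $\det a$ is bounded below, $\tau\ge c>0$.

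Differentiating $\log\det S=\log H$ along a right invariant field $Y$ of bounded size gives
\[
\mL(Yu)=(\log H)_rYu+O(1).
\]
From this, \eqref{hess}, and $X_j=Y_j+2(Jx)_jT$, we get
\begin{equation}\label{y}
\DX y=S+\theta J,\qquad\mL y=4Jab+O(1+|\theta|),\qquad\theta\,\mL\theta\ge-C|\theta| .
\end{equation}
Since $\tr[(S+\theta J)a(S+\theta J)^T]=\tr S+\theta^2\tau$, it follows that
\begin{equation}\label{bern}
\mL|y|^2\ge2\tr S+2\theta^2\tau-C\sqrt\tau\,|b|_a-C(1+|\theta|),\qquad\mL\theta^2\ge2|b|_a^2-C|\theta| .
\end{equation}
We also note that, for $\lambda$ large,
\begin{equation}\label{Xi}
\Xi:=e^{\lambda|x|^2}\quad\text{satisfies}\quad\mL\Xi=2\lambda\Xi\,(\tau+2\lambda|x|_a^2-d\cdot x)\ge\tau .
\end{equation}
This is clear where $\tau\ge2|d||x|$. Elsewhere $\tau\le C$ and $|x|\ge c$, so $a\ge cI$ and $2\lambda|x|_a^2\ge d\cdot x$.

\begin{lemma}\label{grad}
If $D\Subset D'\Subset\Omega$, then $|Tu|\le C$ in $D$, where $C$ depends on $D$, $D'$, and the above quantities in $D'$.
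\end{lemma}

\begin{proof}
Take $\ell=0$ and a cut-off $\chi\in C_c^\infty(D')$ with $0\le\chi\le1$ and $\chi=1$ in $D$. We have $|\DX|y|^2|_a^2\le C(\tr S+\theta^2\tau)$. So \eqref{bern} and Young's inequality give
\[
\mL(\chi^2|y|^2)\ge\chi^2\theta^2\tau-C\chi^2\sqrt\tau\,|b|_a-C\tau,\qquad
\mL(\chi^4\theta^2)\ge\chi^4|b|_a^2-C\chi^2\theta^2\tau-C\tau .
\]
For $K_1$ large and then $K_2$ large, $\mL(\chi^4\theta^2+K_1\chi^2|y|^2+K_2\Xi)>0$. This function therefore attains its maximum on $\partial D'$, where $\chi=0$.
\end{proof}

\subsection{Second derivatives along a variable direction}

The next lemma shows how a direction may vary without creating uncontrolled third derivatives. Its two conditions on $\eta$ are satisfied, for instance, by contact vector fields.

\begin{lemma}\label{second}
Let $\xi=\zeta\cdot X+\eta T$ be a smooth vector field near $p_0$, and set $V=J\zeta$, $\beta=\DX\zeta$. Assume that at $p_0$ we have $|\zeta|+|\eta|\le C$, $D^2u(\xi,\xi)\ge0$, and
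\begin{equation}\label{contact}
\DX\eta=2V,\qquad L_0\eta=2\tr(a\,\DX V).
\end{equation}
Then at $p_0$
\begin{align*}
\mL[D^2u(\xi,\xi)]\ge{}&-2\tr(\beta^2)-4\langle\beta^TV,b\rangle_a+2(S\zeta+\eta b)\cdot\mL\zeta\\
&-C(1+|\tr\beta|)(1+\tr S+|b|).
\end{align*}
\end{lemma}

\begin{proof}
By a left translation we may assume $p_0=0$. In the right invariant frame, $\xi=\sum_l\zeta_lY_l+\tilde\eta T$ with $\tilde\eta=\eta+2\zeta\cdot Jx$. Note that $a^{ij}\beta_{li}J_{lj}=-\tr(aJ\beta)$ and $\DX V=J\beta$. So \eqref{contact} gives, at the origin,
\[
\DX\tilde\eta=0,\qquad\mL\tilde\eta=L_0\eta-4\tr(aJ\beta)=-2\tr(aJ\beta).
\]
Let $Y$ be the right invariant field with $Y(0)=\xi(0)$, and let $P=YS=\DX^2(Yu)$. We expand $D^2u(\xi,\xi)$ as a quadratic form in $(\zeta,\tilde\eta)$. At the origin the product rule yields
\begin{align*}
\mL[D^2u(\xi,\xi)]={}&\mL(Y^2u)+4a^{ij}\beta_{li}X_j[D^2u(Y_l,Y)]+2\tr(a\beta^TS\beta)\\
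&+2(S\zeta+\eta b)\cdot\mL\zeta-4\tr(aJ\beta)\,TYu .
\end{align*}
Since $[Y,Y_l]=-2V_l(0)T$, we have $D^2u(Y_l,Y)=Y_lYu-V_l(0)Tu$. At the origin $X_jY_l=Y_lX_j=X_lX_j$, so by \eqref{hess}
\[
X_j[D^2u(Y_l,Y)]=P_{lj}-J_{lj}TYu-V_lb_j .
\]
The terms containing $TYu$ cancel, and we are left with
\begin{equation}\label{ident}
\begin{aligned}
\mL[D^2u(\xi,\xi)]={}&\mL(Y^2u)+4\tr(a\beta^TP)+2\tr(a\beta^TS\beta)\\
&-4\langle\beta^TV,b\rangle_a+2(S\zeta+\eta b)\cdot\mL\zeta .
\end{aligned}
\end{equation}

Now differentiate the equation along $Y$, once and twice. By \eqref{H} we have $(\log H)_{qq}\ge-d\otimes d/m$, and also $(\log H)_rY^2u\ge0$ at the origin. Hence, with $v=\DX Yu$,
\[
\tr(aP)=d\cdot v+O(1),\qquad\mL(Y^2u)\ge\tr(aPaP)-\tfrac1m(d\cdot v)^2-C(1+|v|).
\]
Put $\tilde P=a^{1/2}Pa^{1/2}$ and $\tilde\beta=S^{1/2}\beta a^{1/2}$. Then
\begin{align*}
\tr(aPaP)+4\tr(a\beta^TP)+2\tr(a\beta^TS\beta)&=|\tilde P+\tilde\beta+\tilde\beta^T|^2-2\tr(\beta^2)\\
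&\ge\tfrac1m\big(\tr(aP)+2\tr\beta\big)^2-2\tr(\beta^2)\\
&\ge\tfrac1m(d\cdot v)^2-C(1+|\tr\beta|)|v|-2\tr(\beta^2).
\end{align*}
Finally $v=S\zeta+\eta b+V\,Tu$, so $|v|\le C(1+\tr S+|b|)$. Inserting these bounds in \eqref{ident} completes the proof.
\end{proof}

\subsection{The basic maximum principle}

At a point where $\psi\ge0$, we associate to $(e,s,z)\in\R^m\times\R\times\R$ the vector $\xi=\zeta\cdot X+\eta T$ given by
\begin{equation}\label{family}
J\zeta=V:=\psi^2e+\mu y,\qquad\mu:=\psi(s-z),\qquad\eta:=z\psi^2 .
\end{equation}
For $e=0$, $s=0$, $z=1$ this is the contact vector field with Hamiltonian $\psi^2$. Given $A\ge2$, define
\[
N=A|e|^2+s^2+z^2,\qquad W=\max_{N=1}\big(D^2u(\xi,\xi)\big)^+ ,
\]
\[
\Lambda=1+\max\big\{D^2u(\zeta\cdot X+\eta T,\,\zeta\cdot X+\eta T):|\zeta|^2+\eta^2\le1\big\}.
\]
The choice $s=z$ in \eqref{family} produces all directions, and $|\xi|\le C\psi$ when $N=1$. Therefore
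\begin{equation}\label{WL}
A^{-1}\psi^4(\Lambda-1)\le W\le C\psi^2\Lambda .
\end{equation}

\begin{proposition}\label{basic}
For each $\e\in(0,1]$ there are constants $A$ and $C_\e$ with the following property. Let $D\Subset\Omega$ be open, with $\psi>0$ in $D$. Let $g$ be smooth near $\ol D$ and satisfy
\begin{equation}\label{g}
g\ge-1,\qquad\mL g+150\,|\DX g|_a^2\le-\e\tau\quad\text{in }D .
\end{equation}
Then
\[
\max_{\ol D}e^{-g}W\le\max_{\partial D}e^{-g}W+C_\e .
\]
The constants do not depend on $g$.
\end{proposition}

\begin{proof}
Put $\mE=\tau+\tr S+|b|_a^2$. Note that $|b|\le(\tr S)^{1/2}|b|_a\le\mE$. By \eqref{bern} and \eqref{Xi} there is $K_1$ such that $\Theta=|y|^2+\theta^2+K_1\Xi$ satisfies
\begin{equation}\label{Theta}
|\Theta|\le C,\qquad\mL\Theta\ge\mE,\qquad|\DX\Theta|_a^2\le C\mE .
\end{equation}
For a constant $K$ to be chosen, we maximize
\[
G+K\Theta,\qquad G:=\frac{D^2u(\xi,\xi)}{e^gN},
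\]
over $p\in\ol D$ and $(e,s,z)\ne0$. It suffices to bound $G$ at a maximum point with $p_0\in D$ and $G>0$. We normalize $N=1$ there.

\emph{Step 1: extension of $(e,s,z)$.} Set $m'=-\mL\psi=m-d\cdot y$, which is bounded. We extend $e,s,z$ to quadratic polynomials in $x$ so that, at $p_0$,
\begin{equation}\label{jets}
\begin{aligned}
\DX e&=0,&\mL e&=-\frac{2|y|_a^2}{\psi^2}\,e,\\
\DX s&=-\frac{s}{\psi}\,y,&\mL s&=-\frac{6s|y|_a^2}{\psi^2}-\frac{4\langle e,y\rangle_a}{\psi}-\frac{2m'z}{\psi},\\
\DX z&=2e+\frac{2s}{\psi}\,y,\qquad&\mL z&=\frac{2m's}{\psi}-2d\cdot e .
\end{aligned}
\end{equation}
Now $\xi$ is a vector field, and $G+K\Theta$ is a function of $p$ with a local maximum at $p_0$. All the computations below take place at $p_0$.

From \eqref{family} and \eqref{y},
\begin{equation}\label{DV}
\DX\mu=(z-4s)y-2\psi e,\qquad\DX V=-2\psi\,e\otimes y+y\otimes\DX\mu+\mu(S+\theta J).
\end{equation}
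We have $\DX\eta=\psi^2\DX z-2z\psi y=2V$. Since $L_0z=2ms/\psi$ and $L_0\psi=-m$, we also have
\[
L_0\eta=2m\psi(s-z)-8\psi\langle e,y\rangle_a+2(z-4s)|y|_a^2=2\tr(a\,\DX V).
\]
Thus \eqref{contact} holds.

\emph{Step 2: the numerator.} By \eqref{DV},
\[
\beta=-J\DX V=\beta_0-\mu JS,\qquad\beta_0=O(1).
\]
We have $\tr(JS)=0$. Moreover $\tr(JSJS)\le0$, because $S^{1/2}JS^{1/2}$ is antisymmetric. Hence
\[
\tr\beta=O(1),\qquad-\tr(\beta^2)\ge-C(1+\tr S),
\]
\[
\langle\beta^TV,b\rangle_a=\langle\beta_0^TV,b\rangle_a+\mu\,JV\cdot b=O(\mE).
\]
The second order conditions in \eqref{jets} give
\[
\mL(\psi^2e)=-2m'\psi e,\qquad\mL\mu=-m'(3s+z)+2\psi\,d\cdot e ,
\]
and both quantities are bounded. Using \eqref{y} we obtain
\[
\mL V=O(1)+2(S+\theta J)a\,\DX\mu+4\mu Jab=O(1)+Ja\pi,\qquad\pi:=2\theta\DX\mu+4\mu b .
\]
So $\mL\zeta=O(1)+a\pi$. The point is that the unbounded part of $\mL\zeta$ carries the factor $a$, which cancels $S$:
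\[
(S\zeta+\eta b)\cdot\mL\zeta=O(\tr S+|b|)+\zeta\cdot\pi+\eta\langle b,\pi\rangle_a=O(\mE).
\]
Lemma \ref{second} now yields
\begin{equation}\label{num}
\mL[D^2u(\xi,\xi)]\ge-C_1\mE ,
\end{equation}
with $C_1$ independent of $A$ and $K$.

\emph{Step 3: the denominator.} Put $B=|s|\,|y|_a/\psi$. In $\mL N$ the two terms containing $m'sz/\psi$ cancel, and \eqref{jets} gives
\begin{align*}
\mL N&=-\frac{4A|e|^2|y|_a^2}{\psi^2}-2B^2+\frac{8s\langle e,y\rangle_a}{\psi}+8|e|_a^2-4z\,d\cdot e\\
&\le-B^2+24|e|_a^2+C|e| .
\end{align*}
Moreover $|\DX N|_a\le6B+4|e|_a$ and $|e|^2\le1/A$. We fix $A$ so large that
\[
\mL N\le-\tfrac1{72}|\DX N|_a^2+\e\tau .
\]
For $\tilde N=e^gN$ it follows from Young's inequality and \eqref{g} that
\begin{equation}\label{den}
\frac{\mL\tilde N}{\tilde N}\le-\frac{|\DX N|_a^2}{144}+145|\DX g|_a^2+\mL g+\e\tau\le-\frac{|\DX\log\tilde N|_a^2}{300}.
\end{equation}

\emph{Step 4: conclusion.} At the maximum point, $\DX G=-K\DX\Theta$ and $\mL G\le-K\mL\Theta$. Since $D^2u(\xi,\xi)=G\tilde N$ and $\tilde N\ge1/3$, the inequalities \eqref{num}, \eqref{den}, and \eqref{Theta} give
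\begin{align*}
-3C_1\mE&\le-K\mL\Theta+2K|\DX\Theta|_a|\DX\log\tilde N|_a-\frac{G}{300}|\DX\log\tilde N|_a^2\\
&\le-K\mE+\frac{CK^2}{G}\,\mE .
\end{align*}
With $K=3C_1+1$ we obtain $G\le CK^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pog}]
By \eqref{Xi}, the function $g=-2\e\Xi$ satisfies \eqref{g} if $\e$ is small. Apply Proposition \ref{basic} in $D\cap\{\psi>0\}$. On the boundary of this set $\psi=0$, hence $W=0$. So $W$ is bounded, and \eqref{WL} gives the conclusion.
\end{proof}

\subsection{The estimate with non-affine barriers}

\begin{proposition}\label{barrier}
Let $D\Subset\Omega$ be open. Let $w$ be smooth near $\ol D$, with $\DX^2w\ge2\gamma I$ for some $\gamma\in(0,1]$, and assume $w\le u$ on $\partial D$. Then
\[
\Lambda\le C\exp\Big(\frac{M}{w-u}\Big)\quad\text{in }D\cap\{u<w\}.
\]
Here $C$ and $M$ depend on $w$ and $D$, but on $u$ and $H$ only through the quantities listed in Theorem \ref{pog}.
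\end{proposition}

\begin{proof}
Put $\Psi=w-u$, and let $M\ge1$ be large. The function $\Lambda e^{-M/\Psi}$ attains its maximum over $D\cap\{\Psi>0\}$ at some point. The definition of $\Lambda$ is left invariant, so we may assume that this point is the origin. Let $\Lambda_0$ and $\Psi_0$ be the values there, so that
\begin{equation}\label{pick}
\Lambda\le\Lambda_0\exp\Big(\frac M\Psi-\frac M{\Psi_0}\Big)\quad\text{in }D\cap\{\Psi>0\}.
\end{equation}
Set
\[
\sigma=\Psi_0/\sqrt M,\qquad\rho=\sigma^{3/4}.
\]
Since $\Psi$ is bounded, $\sigma$ and $\rho$ are as small as we wish for $M$ large. Until $M$ is fixed, the constants below are independent of it.

Let $\ell_0$ be the first order Taylor polynomial of $w$ at the origin. Near the origin,
\[
w-\ell_0\ge\tfrac\gamma2|x|^2-Ct^2 .
\]
We take $\ell=\ell_0-\Psi_0+\sigma^2$, so that $\psi(0)=\sigma^2$, and consider
\[
D_0=D\cap\{|x|<\rho,\ |t|<\sigma,\ \psi>0\}.
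\]
In $\ol{D_0}$ we have
\begin{equation}\label{Psi}
\Psi=\psi+(w-\ell_0)+\Psi_0-\sigma^2\ge\Psi_0-C\sigma^2+\tfrac\gamma2|x|^2\ge\tfrac12\Psi_0 .
\end{equation}
In particular $\ol{D_0}$ does not meet $\partial D$. Since $M/\Psi_0^2=\sigma^{-2}$, \eqref{pick} and \eqref{Psi} imply
\[
\Lambda\le C\Lambda_0\quad\text{in }\ol{D_0}.
\]
On $\ol{D_0}\cap\{|x|=\rho\}$ we have $\Psi\ge\Psi_0+\gamma\rho^2/4$, and $\rho^2\le\Psi_0$. Hence
\[
\Lambda\le\Lambda_0\exp\big(-\tfrac\gamma8\sigma^{-1/2}\big)\quad\text{on }\ol{D_0}\cap\{|x|=\rho\}.
\]

The two ends $|t|=\sigma$ are handled by the weight
\[
g=\log\cosh\frac{\vartheta t}{\rho^2}-\frac{\vartheta|x|^2}{\rho^2},\qquad\vartheta=10^{-3}.
\]
We have $\DX t=Jx$ and $L_0t=0$. So for $|x|\le\rho$,
\[
g\ge-1,\qquad|\DX g|\le\frac{3\vartheta}\rho,\qquad L_0g\le\frac{(\vartheta^2-2\vartheta)\tau}{\rho^2}.
\]
It follows that
\[
\mL g+150|\DX g|_a^2\le\frac{(1351\vartheta^2-2\vartheta)\tau}{\rho^2}+\frac C\rho\le-\tau
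\]
for small $\rho$. Thus \eqref{g} holds with $\e=1$. Moreover $g(0)=0$, and $e^{-g}\le C\exp(-\vartheta\sigma^{-1/2})$ where $|t|=\sigma$.

On the remaining part of $\partial D_0$ we have $\psi=0$, hence $W=0$. Proposition \ref{basic} and \eqref{WL} therefore give
\[
\sigma^8(\Lambda_0-1)\le C+C\Lambda_0\exp(-c\,\sigma^{-1/2}).
\]
We fix $M$ so large that the last term is at most $\sigma^8\Lambda_0/2$. Then $\Lambda_0\le C\sigma^{-8}$, and
\[
\Lambda_0e^{-M/\Psi_0}\le CM^4\Psi_0^{-8}e^{-M/\Psi_0}\le C .\qedhere
\]
\end{proof}

\section{Regularity and the Dirichlet problem}\label{reg}

\subsection{The singular set}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly $\Gamma_u\ge u$. Suppose $u$ is smooth near $p_0$. Then $\DX^2u>0$ there, because $H>0$. So $u$ remains $\mX$-convex after we add a small positive bump centred at $p_0$, and $\Gamma_u(p_0)>u(p_0)$.

Conversely, let $\Gamma_u(p_0)>u(p_0)$. There is an $\mX$-convex $w\in C(\ol\Omega)$ with $w\le u$ on $\partial\Omega$ and $w(p_0)>u(p_0)$. Subtract from $w$ a small constant, mollify it by \eqref{moll}, and add a small multiple of $|x|^2$. We obtain an open set $D\Subset\Omega$ containing $p_0$ and a smooth function near $\ol D$, still called $w$, such that
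\[
\DX^2w\ge2\gamma I,\qquad w<u\ \text{ on }\partial D,\qquad w(p_0)>u(p_0).
\]

Take $D\Subset D'\Subset\Omega$, and let $u_\delta$ be given by Proposition \ref{density} in $D'$. By $\mX$-convexity and Lemma \ref{grad}, the $u_\delta$ are bounded in $C^1(\ol D)$. For small $\delta$ we have $w<u_\delta$ on $\partial D$, and $w-u_\delta\ge c>0$ in a fixed ball around $p_0$. Proposition \ref{barrier}, applied to \eqref{MAd}, gives $D^2u_\delta\le CI$ in this ball, with $C$ independent of $\delta$. So $u$ is semiconcave near $p_0$, and it is smooth there by Proposition \ref{semiconcave}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sing} (i)]
An $\mX$-convex function on $\He^n$ is twice differentiable a.e. in the intrinsic sense \cite{GM2,Mag}. Translate such a point to the origin, so that
\[
u=P+o(|x|^2+|t|),
\]
where $P$ is a polynomial of homogeneous degree at most two. Blowing up and using the stability of subsolutions, we find that the constant matrix $\DX^2P$ is nonnegative with positive determinant. Hence, for some $\e>0$ and every $\rho>0$, the function
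\[
w=P+\tfrac12\e\rho^2-\e\rho^{-2}(|x|^4+t^2)
\]
is $\mX$-convex in the ball $\{|x|^4+t^2<\rho^4\}$. We have $w(0)>u(0)$, and $w<u$ on the boundary of the ball if $\rho$ is small. By Theorem \ref{main}, $u$ is smooth near the origin. So $\Sing u$ is a null set.

Suppose now that $\Sing u$ has a compact connected component. Being locally compact, $\Sing u$ then has a nonempty subset $E$ which is compact and relatively open. Choose $\chi\in C_c^\infty(\Omega)$ equal to $1$ near $E$ and such that the support of $D\chi$ does not meet $\Sing u$. On this support $u$ is smooth and $\DX^2u>0$, so $u+\e\chi$ is $\mX$-convex for small $\e>0$. Theorem \ref{main}, applied in an open set $D\Subset\Omega$ containing the support of $\chi$, shows that $u$ is smooth near $E$. This is a contradiction.
\end{proof}

In particular, a solution that is smooth outside a compact subset of $\Omega$, or outside a relatively closed set of zero Euclidean length, is smooth everywhere.

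\subsection{The H\"older threshold}

\begin{proof}[Proof of Theorem \ref{sing} (ii)]
We may assume $\alpha\le1$. Fix a Euclidean ball $B_R(p_0)\Subset\Omega$ and consider the mollifications \eqref{moll}. The point $p'\circ p$ is an affine function of $p'$ and the mollifier is even. So in this ball
\[
|u^{(\e)}-u|\le C\e^{1+\alpha}.
\]
Since $X_ju^{(\e)}=(X_ju)^{(\e)}$ and $X_ju\in C^{\alpha}$, we also have $\DX^2u^{(\e)}\le C\e^{\alpha-1}I$. By Lemma \ref{smoothing} and the concavity of $\det^{1/m}$, $\det\DX^2u^{(\e)}\ge c$. Therefore
\[
\DX^2u^{(\e)}\ge c\,\e^{\kappa}I,\qquad\kappa=(1-\alpha)(m-1).
\]
For a small $c'>0$, independent of $\e$, the function
\[
w=u^{(\e)}+c'\e^\kappa\big(\tfrac12R^2-|p-p_0|^2\big)
\]
is thus $\mX$-convex in $B_R(p_0)$. The assumption $\alpha>1-1/n$ means exactly that $\kappa<1+\alpha$. So for small $\e$ we have $w<u$ on $\partial B_R(p_0)$ and $w(p_0)>u(p_0)$, and Theorem \ref{main} applies. The sharpness is shown by the next example.
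\end{proof}

\begin{example}
Let $n\ge2$ and write $x=(x',x_m)$. Pogorelov's function \cite{Po}
\[
u(x)=|x'|^{2-2/m}(1+x_m^2)
\]
is convex near the origin of $\R^m$, and there it is a viscosity solution of $\det D^2u=f$ with $f$ smooth and positive. Regard it as a function on $\He^n$ independent of $t$. Restricting test functions to horizontal planes, we see that it solves $\det\DX^2u=f$. It is of class $C^{1,1-1/n}$ and is singular on $\{x'=0\}$.
\end{example}

\subsection{Classical solutions of the Dirichlet problem}

\begin{proof}[Proof of Theorem \ref{dir}]
(i) Let $u=\ell$ on $\partial\Omega$, with $\ell$ affine. Convexity along horizontal lines gives $u\le\ell$. Equality at an interior point would imply $0=\det\DX^2\ell\ge H>0$. So $u<\ell\le\Gamma_u$ in $\Omega$, and $u$ is smooth by Theorem \ref{main}.

(ii) Uniqueness follows from (a), applied in an exhaustion of $\Omega$. For existence, let $u$ be the supremum of the nonpositive subsolutions; $K(|x|^2-R^2)$ is one of them if $K$ and $R$ are large. Then $u$ is a subsolution, it is negative as in (i), and it is a solution by Perron's method. In view of (i), we only have to show that $u(p)\to0$ as $p\to p_0\in\partial\Omega$.

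Let $\ell$ be affine, with $\ell(p_0)=0$ and $\ell>0$ in $\Omega$. If $T\ell\ne0$, then $\DX\ell=(T\ell)J(x-x_0)$ for some $x_0\in\R^m$. For $\e\in(0,1)$ set
\[
v=-K_1\sqrt\ell+\e(|x|^2-R^2)+K_2\,\e\big(\sqrt{|x-x_0|^2+\e^2}-R\big),
\]
with $R$ independent of $\e$ and so large that $v\le0$. The three terms are $\mX$-convex. Where $|x-x_0|\le\e$, the horizontal Hessian of the third term is at least $K_2I/3$. Elsewhere the first two terms give $\det\DX^2v\ge cK_1\e^{m+1}$. So $v$ is a subsolution if $K_2$ is large, independently of $\e$, and $K_1$ is large depending on $\e$. If $T\ell=0$, then $\DX\ell$ is a nonzero constant and the third term can be omitted. In both cases
\[
\liminf_{p\to p_0}u(p)\ge v(p_0)\ge-C\e ,
\]
and we let $\e\to0$.
\end{proof}

\begin{example}
Let $\Omega$ be uniformly $\mX$-convex in the sense of \cite{BM}, and let the boundary data be merely continuous. Suppose that $H$ satisfies \eqref{H} and the hypotheses of \cite[Theorem 1.3]{BM}. That theorem provides a solution $u$ of \eqref{MA} and a solution $u_0$ of $\det\DX^2u_0=0$ with the same data, and $u_0=\Gamma_u$ by comparison. By Theorem \ref{main}, $u$ is smooth exactly in the set $\{u<u_0\}$.
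\end{example}

\begin{example}
Let $H=k(p)(1+|q|^2)^{(m+2)/2}$, with $k\in C^\infty(\ol\Omega)$ positive. Then \eqref{H} holds. Let $\Omega$ be a smooth $\mX$-convex domain in the sense of \cite{BM}. Combining \cite[Theorem 1.2]{BM} with Theorem \ref{dir} (i), we obtain the following criterion. There is an $\mX$-convex function in $C^\infty(\Omega)\cap C(\ol\Omega)$, vanishing on $\partial\Omega$, whose graph has horizontal Gauss curvature $k$, if and only if there is a continuous subsolution vanishing on $\partial\Omega$.
\end{example}

\begin{remark}
The construction \eqref{family} uses that the centre is one-dimensional and that $J$ is invertible. We do not know whether Theorem \ref{main} holds in every Carnot group, nor whether the exponent $4$ in Theorem \ref{pog} is optimal. In $\R^m$ each point of the contact set $\{u=\Gamma_u\}$ lies on a segment where $u$ is affine. We do not prove the corresponding statement for horizontal segments in $\He^n$.
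\end{remark}

\begin{thebibliography}{99}
\bibitem{BCK} Z. M. Balogh, A. Calogero, A. Krist\'aly, Sharp comparison and maximum principles via horizontal normal mapping in the Heisenberg group, J. Funct. Anal. 269 (2015), 2669--2708.
\bibitem{BG} M. Bardi, A. Goffi, New strong maximum and comparison principles for fully nonlinear degenerate elliptic PDEs, Calc. Var. Partial Differential Equations 58 (2019); arXiv:1812.09589.
\bibitem{BM} M. Bardi, P. Mannucci, Comparison principles and Dirichlet problem for equations of Monge-Amp\`ere type associated to vector fields, arXiv:0912.4368; revised version in Forum Math. 25 (2013), 1291--1330. Our numbering refers to the 2009 preprint.
\bibitem{BT} E. Bedford, B. A. Taylor, The Dirichlet problem for a complex Monge-Amp\`ere equation, Invent. Math. 37 (1976), 1--44.
\bibitem{BB} M. Bramanti, L. Brandolini, $L^p$ estimates for nonvariational hypoelliptic operators with VMO coefficients, Trans. Amer. Math. Soc. 352 (2000), 781--822.
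\bibitem{Ca} L. A. Caffarelli, A localization property of viscosity solutions to the Monge-Amp\`ere equation and their strict convexity; Interior $W^{2,p}$ estimates for solutions of the Monge-Amp\`ere equation, Ann. of Math. 131 (1990), 129--134 and 135--150.
\bibitem{CC} L. A. Caffarelli, X. Cabr\'e, Fully nonlinear elliptic equations, Amer. Math. Soc., Providence, 1995.
\bibitem{CY} S.-Y. Cheng, S.-T. Yau, On the regularity of the Monge-Amp\`ere equation $\det(\partial^2u/\partial x_i\partial x_j)=F(x,u)$, Comm. Pure Appl. Math. 30 (1977), 41--68.
\bibitem{CW} K.-S. Chou, X.-J. Wang, A variational theory of the Hessian equation, Comm. Pure Appl. Math. 54 (2001), 1029--1064.
\bibitem{CIL} M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, Bull. Amer. Math. Soc. 27 (1992), 1--67.
\bibitem{DGN} D. Danielli, N. Garofalo, D.-M. Nhieu, Notions of convexity in Carnot groups, Comm. Anal. Geom. 11 (2003), 263--341.
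\bibitem{Go} A. Goffi, Interior a priori estimates for supersolutions of fully nonlinear subelliptic equations under geometric conditions, arXiv:2305.17122.
\bibitem{GM1} C. E. Guti\'errez, A. Montanari, Maximum and comparison principles for convex functions on the Heisenberg group, Comm. Partial Differential Equations 29 (2004), 1305--1334.
\bibitem{GM2} C. E. Guti\'errez, A. Montanari, On the second order derivatives of convex functions on the Heisenberg group, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) 3 (2004), 349--366.
\bibitem{JLMS} P. Juutinen, G. Lu, J. J. Manfredi, B. Stroffolini, Convex functions on Carnot groups, Rev. Mat. Iberoam. 23 (2007), 191--200.
\bibitem{Kr} N. V. Krylov, Quasiderivatives and interior smoothness of harmonic functions associated with degenerate diffusion processes, Electron. J. Probab. 9 (2004), 615--633.
\bibitem{LMS} G. Lu, J. J. Manfredi, B. Stroffolini, Convex functions on the Heisenberg group, Calc. Var. Partial Differential Equations 19 (2004), 1--22.
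\bibitem{Mag} V. Magnani, Lipschitz continuity, Aleksandrov theorem and characterizations for H-convex functions, Math. Ann. 334 (2006), 199--233.
\bibitem{Me} G. Neelakantan Memana, A regularity theorem for fully nonlinear maximally subelliptic PDE, arXiv:2409.04344.
\bibitem{Po} A. V. Pogorelov, The Minkowski multidimensional problem, Winston, Washington, 1978.
\bibitem{TZ} N. S. Trudinger, W. Zhang, Hessian measures on the Heisenberg group, J. Funct. Anal. 264 (2013), 2335--2355.
\bibitem{Ur} J. I. E. Urbas, Regularity of generalized solutions of Monge-Amp\`ere equations, Math. Z. 197 (1988), 365--393.
\bibitem{Zh} W. Zhou, Interior regularity of fully nonlinear degenerate elliptic equations, I: Bellman equations with constant coefficients, arXiv:1302.7062.
\end{thebibliography}

\end{document}
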